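# Edge-Weighted Online Stochastic Matching: Beating 0.7

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time 0.7002-competitive algorithm for edge-weighted online stochastic matching with arbitrary arrival rates and no free disposal. The best previous ratio was 0.662. We also show that no online algorithm is 0.7027-competitive, so the optimal ratio is now determined to within 0.0025. The algorithm re-solves a transportation problem on the remaining offline vertices and removes each of them at a prescribed rate, which keeps their availabilities exactly independent.

## 1. Introduction

### The model

An instance has a finite set $J$ of offline vertices, a finite set $I$ of online types with rates $\lambda_i>0$, and weights $w_{ij}\ge 0$. Non-edges have weight zero. The algorithm knows the instance. There are two standard arrival models.

- In the *Poisson model*, each type $i$ arrives according to an independent Poisson process of rate $\lambda_i$ on $[0,1]$.
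- In the *i.i.d. model*, there are exactly $n=\sum_i\lambda_i$ arrivals, each independently of type $i$ with probability $\lambda_i/n$.

Each arrival must be immediately and irrevocably matched to an unmatched offline vertex or discarded. We write $\mathrm{ALG}$ for the expected weight of the algorithm's matching, and $\mathrm{OPT}$ for the expected maximum weight of a matching in the realized graph. The algorithm is $\alpha$-competitive if $\mathrm{ALG}\ge\alpha\,\mathrm{OPT}$ on every instance.

### Previous results

| Ratio | Reference |
|---|---|
| $1-1/e\approx0.632$ | Feldman, Mehta, Mirrokni and Muthukrishnan [1] |
| $0.645$ | Yan [2] |
| $0.650$ | Feng, Qiu, Wu and Zhou [3] |
| $0.662$ | Yan [4] |
| **$0.7002$** | **this paper** |

The analyses in [2–4] compare the algorithm with the Jaillet–Lu linear program, against which $0.663$ is impossible [4]. Huang, Shu and Yan [5] proved that no algorithm is $0.703$-competitive against $\mathrm{OPT}$.

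For *unweighted* graphs, Dütting, Feldman and Molina [6] recently obtained the ratio $1-e^{1-e}$, matching the upper bound of Chierichetti, Giacchini, Panconesi and Vattani [7]. Their algorithm is not polynomial-time. Their main tool expresses $\mathrm{OPT}$ exactly as the expected value of a fractional problem with exponentially distributed capacities. They prove this identity for edge weights too, and leave open how to use it for edge-weighted online guarantees.

### New results

**Theorem 1.** There is a polynomial-time online algorithm for edge-weighted online stochastic matching that is $0.7002$-competitive in the Poisson model. In the i.i.d. model, its ratio is at least $0.7002-n^{-1/2}$ for every $n$, and at least $0.7002$ for all sufficiently large $n$.

**Theorem 2.** No online algorithm is $0.7027$-competitive, either in the Poisson model or in the i.i.d. model with $n$ sufficiently large.

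Theorem 1 is the main result. Theorem 2 slightly sharpens the bound of [5]. Together they reduce the gap between the known bounds from $0.041$ to $0.0025$.

From [6] we take the exponential-capacity identity and the idea of taking conditional expectations of the resulting offline allocation. We include a short, different proof of the identity, so the paper is self-contained. The new ingredients are:

1. an algorithm whose set of available vertices has a product distribution at all times (Section 3);
2. a reduction of the whole weighted analysis to a one-variable inequality, using a monotonicity property of transportation problems (Section 4);
3. an explicit removal schedule that satisfies this inequality (Section 5).

We work in the Poisson model unless stated otherwise.

## 2. The transportation problem

For supplies $b\in\mathbb R_{\ge0}^I$ and capacities $c\in\mathbb R_{\ge0}^J$, let

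$$
G(b,c)=\max\Big\{\sum_{i,j}w_{ij}x_{ij}\ :\ x\ge0,\ \ \sum_jx_{ij}\le b_i\ \ \forall i,\ \ \sum_ix_{ij}\le c_j\ \ \forall j\Big\}.
$$

The function $G$ is nondecreasing, concave, positively homogeneous and Lipschitz. The dual program minimizes $b\cdot\alpha+c\cdot\beta$ subject to $\alpha,\beta\ge0$ and $\alpha_i+\beta_j\ge w_{ij}$.

### 2.1 Monotonicity

Fix an order on $I\times J$. Let $X(c)$ be the lexicographically largest optimal solution for $G(\lambda,c)$. It is piecewise linear in $c$, and in particular measurable.

**Lemma 3.** For all $i$ and $j$, the entry $X_{ij}(c)$ is nondecreasing in $c_j$ when the other capacities are fixed.

*Proof.* Let $c'$ be obtained from $c$ by increasing $c_j$. Put $x=X(c)$ and $x'=X(c')$, and suppose that $x'_{ij}<x_{ij}$.

View solutions as circulations by adding a root $r$. The arcs from $r$ to the types carry the row sums, and the arcs from the offline vertices to $r$ carry the column sums. Decompose $x'-x$ into flows around simple cycles, each agreeing in sign with $x'-x$ on every arc it uses.

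One of these cycle flows, say $C$, decreases the arc $(i,j)$. Its only other arc at $j$ is either an increased arc $(i',j)$ or the decreased arc $(j,r)$. So $C$ does not increase $(j,r)$.

On every arc, both $x+C$ and $x'-C$ lie between $x$ and $x'$. Hence $x+C$ is feasible for $c$, and $x'-C$ is feasible for $c'$. The vector $\big(w\cdot C,(C_e)_{e\in I\times J}\big)$ is nonzero. If it is lexicographically positive, then $x+C$ contradicts the choice of $x$. Otherwise $x'-C$ contradicts the choice of $x'$. ∎

### 2.2 Exponential capacities

Throughout, $Z=(Z_j)_{j\in J}$ is a vector of independent exponential random variables of mean 1.

**Proposition 4** (Dütting, Feldman and Molina [6]). $\mathrm{OPT}=\mathbb E\,G(\lambda,Z)$.

*Proof.* We first show that, for integral $b$ and $c$,

$$
G(b,c)=\sum_{i:\,b_i\ge1}b_i\big[G(b,c)-G(b-e_i,c)\big]+\sum_jc_j\big[G(b,c+e_j)-G(b,c)\big].\tag{1}
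$$

This is a form of the classical description of the extreme dual solutions of an assignment problem [9, 10]. Denote the two bracketed differences by $\bar\alpha_i$ and $\bar\beta_j$. By weak duality, every optimal dual solution at $(b,c)$ has $\alpha_i\le\bar\alpha_i$ and $\beta_j\ge\bar\beta_j$.

Each of these bounds is attained by some optimal dual solution. To see this, let $\theta\in[0,1]$. By total unimodularity, a feasible solution at $(b,c+\theta e_j)$ is a convex combination of integral solutions whose row and column sums are roundings of the original ones. Those with $j$-th column sum $c_j+1$ have total coefficient at most $\theta$. Thus

$$G(b,c+\theta e_j)\le G(b,c)+\theta\bar\beta_j,$$

and concavity gives equality. Take a dual solution that is optimal at $\theta=1/2$. Its objective is affine in $\theta$, dominates $G(b,c+\theta e_j)$ on $[0,1]$, and agrees with it at $1/2$. The two affine functions therefore coincide. So this dual solution is optimal at $(b,c)$ and has $\beta_j=\bar\beta_j$. The same argument on the segment from $b-e_i$ to $b$ handles $\bar\alpha_i$.

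If $(\alpha,\beta)$ and $(\alpha',\beta')$ are optimal, then $(\alpha\vee\alpha',\beta\wedge\beta')$ and $(\alpha\wedge\alpha',\beta\vee\beta')$ are feasible and have the same total objective. Both are therefore optimal. Hence a single optimal dual solution attains all the bounds, and strong duality gives (1).

Now let $s\ge1$. Let $B_i(s)$ be Poisson with mean $s\lambda_i$, and let $C_j(s)$ be geometric on $\{1,2,\dots\}$ with mean $s$, all independent. Their probability mass functions $p_k$ satisfy

$$
s\,\partial_sp_k=kp_k-(k+1)p_{k+1}\quad\text{(Poisson)},\qquad
s\,\partial_sp_k=(k-1)p_{k-1}-kp_k\quad\text{(geometric)}.
$$

Put $g(s)=\mathbb E\,G(B(s),C(s))$. We may differentiate termwise, because $G$ grows at most linearly and the tails are exponentially small, locally uniformly in $s$. Summation by parts shows that $s\,g'(s)$ is the expectation of the right side of (1) at $(B(s),C(s))$. Hence $s\,g'(s)=g(s)$, and by homogeneity

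$$
\mathrm{OPT}=g(1)=\frac{g(s)}s=\mathbb E\,G\Big(\frac{B(s)}s,\frac{C(s)}s\Big).
$$

Let $s\to\infty$. Then $B(s)/s\to\lambda$ in $L^1$. Under the coupling $C_j(s)=\lceil -Z_j/\ln(1-1/s)\rceil$, also $C(s)/s\to Z$ in $L^1$. The claim follows because $G$ is Lipschitz. ∎

## 3. The algorithm

A *schedule* is a continuous, piecewise $C^1$, nonincreasing function $u:[0,1]\to(0,1]$ with $u(0)=1$ and bounded *hazard rate* $h(t)=-u'(t)/u(t)$. We will use one schedule for all instances.

> **Algorithm.** Maintain a set $S$ of *live* offline vertices, initially $J$. At time $t$, let $x=x(t,S)$ be an optimal solution for $G(\lambda,h(t)\mathbf 1_S)$, chosen by a fixed deterministic rule.
>
> 1. If a vertex of type $i$ arrives, match it to $j$ with probability $x_{ij}/\lambda_i$ and remove $j$ from $S$. With the remaining probability, discard the arrival.
> 2. In addition, *retire* each $j\in S$ at rate $h(t)-\sum_ix_{ij}$. A retired vertex is removed from $S$ and is never matched.

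The supply constraints make the probabilities in step 1 valid. The capacity constraints ensure that only live vertices are matched and that the rates in step 2 are nonnegative.

For $q\in[0,1]$, let $U_q$ be a random subset of $J$ that contains each vertex independently with probability $q$.

**Lemma 5.** The live set at time $t$ is distributed as $U_{u(t)}$, and

$$
\mathrm{ALG}=\int_0^1\mathbb E\,G\big(\lambda,h(t)\mathbf 1_{U_{u(t)}}\big)\,dt.
$$

*Proof.* The live set is a time-inhomogeneous Markov chain whose only transitions are $S\to S\setminus\{j\}$ for $j\in S$. Step 1 contributes rate $\sum_ix_{ij}$ to this transition, and step 2 raises the total to exactly $h(t)$.

These are the transition rates of the chain in which vertices disappear independently with hazard rate $h$. In that chain, each vertex survives to time $t$ with probability $\exp(-\int_0^th)=u(t)$.

In state $S$ at time $t$, expected weight accrues at rate $\sum_{i,j}w_{ij}x_{ij}=G(\lambda,h(t)\mathbf 1_S)$. Taking expectations and integrating gives the formula. ∎

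## 4. Reduction to a one-variable inequality

For $x\in[0,1]$ and $q\in(0,1]$, define

$$
f(x,q)=\int_{1-x}^1\min\Big\{1,\frac qr\Big\}\,dr,
\qquad
\psi(q)=\int_q^1\Big(1-\frac qr\Big)dr=1-q+q\ln q.
$$

Explicitly,

$$
f(x,q)=\begin{cases}x-\psi(q),&q\ge1-x,\\ -q\ln(1-x),&q<1-x.\end{cases}
$$

The integral definitions also give

$$
x-\psi(q)\le f(x,q)\le x,\qquad f(x,q)\le f(1,q)=q(1-\ln q),\qquad \psi(q)\le\frac{(1-q)^2}{2q}.\tag{2}
$$

**Lemma 6.** Let $Y$ be exponential with mean 1. Let $\varphi$ be nondecreasing with $0\le\varphi(z)\le z$, and put $x=\mathbb E\,\varphi(Y)$. Then for every $q\in(0,1]$,

$$
\mathbb E\big[\varphi(Y)\,\mathbf 1\{Y>-\ln q\}\big]\ge f(x,q).
$$

*Proof.* We have $\mathbb E[Y\mathbf 1\{Y\le-\ln q\}]=\psi(q)$, so the left side is at least $x-\psi(q)$. This settles the case $q\ge1-x$.

Suppose $q<1-x$. Monotonicity of $\varphi$ and the first case give

$$
\mathbb E[\varphi(Y)\mid Y>-\ln q]\ge\mathbb E[\varphi(Y)\mid Y>-\ln(1-x)]\ge\frac{x-\psi(1-x)}{1-x}=-\ln(1-x).
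$$

Multiplying by $q$ finishes the proof. ∎

**Proposition 7.** Suppose that a schedule $u$ satisfies

$$
K(x):=\int_0^1\min\{-u'(t),\,f(x,u(t))\}\,dt\ \ge\ \gamma x\qquad\text{for all }x\in[0,1].\tag{3}
$$

Then the algorithm is $\gamma$-competitive.

*Proof.* Write $Z_{-j}$ for the coordinates of $Z$ other than $j$. For $j\in J$ and a weight level $v\ge0$, define the random variable

$$
P_j(v)=\mathbb E\Big[\sum_{i:\,w_{ij}>v}X_{ij}(Z)\ \Big|\ Z_{-j}\Big].
$$

It lies in $[0,1]$ because $\sum_iX_{ij}(Z)\le Z_j$. By Proposition 4,

$$
\mathrm{OPT}=\sum_j\mathbb E\int_0^\infty P_j(v)\,dv.\tag{4}
$$

Fix a time $t$ and abbreviate $q=u(t)$ and $h=h(t)$. The set $U=\{j:Z_j>-\ln q\}$ is distributed as $U_q$. We construct a feasible solution for $G(\lambda,h\mathbf 1_U)$ in three steps.

*Step 1: restrict to $U$.* Let

$$
m_{ij}=\mathbb E\big[X_{ij}(Z)\,\mathbf 1\{j\in U\}\mid Z_{-j}\big].
$$

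For fixed $Z_{-j}$, the function $Z_j\mapsto\sum_{i:w_{ij}>v}X_{ij}(Z)$ is at most $Z_j$, and it is nondecreasing by Lemma 3. Lemma 6 therefore gives

$$
\sum_{i:\,w_{ij}>v}m_{ij}\ge f(P_j(v),q)\qquad\text{for all }v\ge0.\tag{5}
$$

*Step 2: keep the heaviest mass.* For each $j$, go through the types with $w_{ij}>0$ in order of decreasing weight. Keep their masses $m_{ij}$ until a total of $qh$ has been kept or the types run out, splitting the last mass if necessary.

Let $\theta_{ij}\in[0,1]$ be the fraction of $m_{ij}$ that is kept, with $\theta_{ij}=0$ if $w_{ij}=0$ or $m_{ij}=0$. Then $\theta_{ij}$ depends only on $Z_{-j}$, and

$$
\sum_{i:\,w_{ij}>v}\theta_{ij}m_{ij}=\min\Big\{qh,\sum_{i:\,w_{ij}>v}m_{ij}\Big\}\qquad\text{for all }v\ge0.\tag{6}
$$

*Step 3: average given $U$.* Set

$$
y_{ij}=\mathbb E\big[\theta_{ij}X_{ij}(Z)\,\mathbf 1\{j\in U\}\mid U\big].
$$

The supply constraints hold for $y$ because they hold for every $X(Z)$. For the capacity constraint at $j$, first condition on the pair $(Z_{-j},\mathbf 1\{j\in U\})$, which determines $U$. By (6) with $v=0$,

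$$
\mathbb E\Big[\sum_i\theta_{ij}X_{ij}(Z)\mathbf 1\{j\in U\}\ \Big|\ Z_{-j},\mathbf 1\{j\in U\}\Big]
=\frac{\mathbf 1\{j\in U\}}q\sum_i\theta_{ij}m_{ij}\le h\,\mathbf 1\{j\in U\}.
$$

The tower property gives $\sum_iy_{ij}\le h\,\mathbf 1\{j\in U\}$. So $y$ is feasible.

Since $\mathbb E\,y_{ij}=\mathbb E[\theta_{ij}m_{ij}]$, equations (5) and (6) yield

$$
\mathbb E\,G(\lambda,h\mathbf 1_U)\ge\sum_j\mathbb E\int_0^\infty\sum_{i:\,w_{ij}>v}\theta_{ij}m_{ij}\,dv
\ge\sum_j\mathbb E\int_0^\infty\min\{qh,\,f(P_j(v),q)\}\,dv.
$$

Here $qh=-u'(t)$, and $P_j(v)$ does not depend on $t$. Integrating over $t$ and applying Lemma 5, (3) and (4), we obtain

$$
\mathrm{ALG}\ge\sum_j\mathbb E\int_0^\infty K(P_j(v))\,dv\ge\gamma\,\mathrm{OPT}.\qquad∎
$$

## 5. An explicit schedule

Set

$$
\kappa=1.006,\qquad u_0=1-0.09\kappa=0.90946,\qquad s_0=1-\ln u_0,\qquad s_1=e^{0.7}s_0,
$$

and define

$$
u(t)=\begin{cases}1-\kappa t^2,&0\le t\le0.3,\\[2pt] \exp\big(1-s_0e^{t-0.3}\big),&0.3\le t\le1.\end{cases}\tag{7}
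$$

This function is continuous and strictly decreasing, with $u(0.3)=u_0$. For $t>0.3$ it solves

$$
-u'=u(1-\ln u)=f(1,u),\tag{8}
$$

the differential equation that also governs the unweighted problem [6, 7].

Numerically, $s_0=1.094904\ldots$ and $s_1=2.204866\ldots$. We use the following two estimates; the integral is evaluated in the Appendix.

$$
u_1:=u(1)=e^{1-s_1}<0.29974,\qquad
A:=\int_{0.3}^1u(t)\,dt=e\int_{s_0}^{s_1}\frac{e^{-s}}s\,ds\in(0.4093,\,0.4094).\tag{9}
$$

**Lemma 8.** The schedule (7) satisfies (3) with $\gamma=0.70024$.

*Proof.* By (9),

$$
1-u_1>\gamma,\qquad\int_0^1u(t)\,dt=0.290946+A>\gamma.\tag{10}
$$

Define

$$
\delta(r)=\int_0^1\Big(1-\frac{u(t)}r\Big)^+dt,
\qquad
L(x)=\int_0^1f(x,u(t))\,dt-\frac{x^2}{4\kappa}.
$$

We first check that $K\ge L$. For $t>0.3$, the minimum in (3) equals $f(x,u(t))$, by (2) and (8). For $t<0.3$, it is at least $f(x,u(t))-(x-2\kappa t)^+$, because $f(x,u(t))\le x$. Since $\int_0^\infty(x-2\kappa t)^+dt=x^2/(4\kappa)$, we get $K\ge L$.

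From the definition of $f$,

$$
L(0)=0,\qquad L'(x)=1-\delta(1-x)-\frac x{2\kappa}.\tag{11}
$$

When $r\le u_0$, only times $t\ge0.3$ contribute to $\delta(r)$. Also $\int_{0.3}^1f(1,u(t))\,dt=u_0-u_1$ by (8). Hence, for $x\ge1-u_0$,

$$
\int_{0.3}^1f(x,u(t))\,dt=u_0-u_1-0.7(1-x)+\int_0^{1-x}\delta(r)\,dr.\tag{12}
$$

Finally, (2) gives

$$
f(x,u(t))\ge x-\frac{\kappa^2t^4}{1.8}\qquad\text{for }t\le0.3.\tag{13}
$$

We now treat three ranges of $x$.

**Range 1: $0\le x\le1-u_0$.** Write $x=\kappa\tau^2$ with $\tau\in[0,0.3]$, so that $u(\tau)=1-x$. Using $u\ge1/3$ on $[\tau,0.3]$,

$$
\delta(1)-\delta(1-x)=\int_0^\tau\kappa t^2\,dt+\frac x{1-x}\int_\tau^1u(t)\,dt
\ge x\Big(\frac\tau3+\frac{0.3-\tau}3+A\Big)\ge\frac x2\ge\frac{x}{2\kappa}.
$$

By (10) and (11), $L'(x)\ge1-\delta(1)=\int_0^1u>\gamma$. Hence $K(x)\ge L(x)\ge\gamma x$ on this range.

**Range 2: $1-u_0\le x\le0.61$.** We show that $L$ is concave here and then check the endpoints.

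Let $r=1-x\in[0.39,u_0]$. Substitute $q=u(t)$ using (8), and note that $1/(1-\ln q)\ge q$. This gives

$$
r^2\delta'(r)=\int_{\{t:\,u(t)<r\}}u(t)\,dt=A-\int_r^{u_0}\frac{dq}{1-\ln q}\le A-\frac{u_0^2-r^2}2<\frac{r^2}2-0.004,
$$

where the last step uses $u_0^2/2>0.4135$. Thus $\delta'(r)<0.496<1/(2\kappa)$. By (11), $L''(x)=\delta'(1-x)-1/(2\kappa)<0$.

Range 1 covers the left endpoint. At the right endpoint, (13) gives

$$
\int_0^{0.3}f(0.61,u(t))\,dt-\frac{0.61^2}{4\kappa}\ge0.183-0.000274-0.092471>(1-u_0)-0.0003.
$$

Since $|u'|\le1$ and $u_1<0.3$, we have $u(t)\le0.3+(1-t)$. So $\delta(r)\ge(r-0.3)^2/(2r)$ for $r\in[0.3,0.39]$, and

$$
\int_0^{0.39}\delta(r)\,dr\ge\frac{0.09^3}{6\cdot0.39}>0.0003.
$$

Combining these two bounds with (12) and (10),

$$
L(0.61)\ge1-u_1-0.7\cdot0.39\ge\gamma-0.39\gamma=0.61\gamma.
$$

By concavity, $K(x)\ge L(x)\ge\gamma x$ on the whole range.

**Range 3: $0.61\le x\le1$.** For $t<0.3$, (13) gives $f(x,u(t))>0.605>0.6036\ge-u'(t)$. So the interval $[0,0.3]$ contributes exactly $1-u_0$ to $K(x)$. By (12) and (10),

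$$
K(x)\ge1-u_1-0.7(1-x)\ge\gamma-\gamma(1-x)=\gamma x.\qquad∎
$$

## 6. Proof of Theorem 1

Proposition 7 and Lemma 8 give the ratio $0.70024$ in the Poisson model.

**Running time.** The schedule (7) has $h(t)\le s_1<3$. To implement retirement, give each offline vertex an independent Poisson clock of rate 3. When the clock of a live vertex $j$ rings, retire $j$ with probability $\big(h(t)-\sum_ix_{ij}\big)/3$. The algorithm then solves one transportation problem per arrival, and at most $3|J|$ further ones in expectation.

The capacity $h(t)$ in these problems may be rounded down to a rational number with relative error at most $10^{-5}$, while keeping the total removal rate at $h(t)$. This does not change the law of the live set. Since $G(\lambda,\theta c)\ge\theta\,G(\lambda,c)$ for $\theta\in[0,1]$, the ratio remains at least $\gamma'=0.70023$.

**The i.i.d. model.** Transfers between the two models appear in [4, 6, 8]. We include a short one for completeness.

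Let $O_k$ be the expected offline optimum for $k$ i.i.d. arrivals. Then $O_k$ is nondecreasing. Also $O_k/k$ is nonincreasing, as one sees by restricting an optimal matching to a random subset of the arrivals. Let $N$ be Poisson with mean $n$, and put

$$
\varepsilon=\frac{\mathbb E(N-n)^+}n=\frac{\mathbb E(n-N)^+}n\le\frac1{2\sqrt n}.
$$

The optimum in the Poisson model satisfies $\mathbb E\,O_N\ge\mathbb E[\min\{N,n\}/n]\,O_n=(1-\varepsilon)O_n$.

Sample in advance the $N$ points of a rate-$n$ Poisson process on $[0,1]$, and simulate the Poisson algorithm with these arrival times.

- If $N\le n$, use the first $N$ real arrivals and discard the rest.
- If $N>n$, place the real arrivals, in order, at a uniformly random set of $n$ of the points. Fill the other points with independently sampled dummy arrivals.

The simulated run has exactly the law of a run in the Poisson model. Given $N$, the positions of the dummies are independent of that run. So the expected weight earned on dummies is at most

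$$
\mathbb E\Big[\mathbf 1\{N>n\}\,\frac{N-n}N\,O_N\Big]\le\varepsilon\,O_n.
$$

The real arrivals therefore earn at least $\big(\gamma'(1-\varepsilon)-\varepsilon\big)O_n\ge(\gamma'-n^{-1/2})\,O_n$. Since $\gamma'>0.7002$, Theorem 1 follows. ∎

## 7. Proof of Theorem 2

We combine the degree distribution of Chierichetti et al. [7] with rare heavy edges, a device used in the hardness proof of Huang, Shu and Yan [5].

**The instance.** Let $|J|=m$, and set

$$
\varepsilon=\frac1m,\qquad s_*=2.213,\qquad\eta=\frac{s_*}{e^{s_*-1}-1}.
$$

There are two kinds of arrivals.

- *Light* arrivals have total rate $m$. Each draws $d\ge2$ with probability $1/(d(d-1))$, and then draws $d$ uniform neighbors with replacement. Its type is its neighbor set, and its edges have weight 1.
- For each $j\in J$, there is a *heavy* type of rate $\varepsilon$ that is adjacent only to $j$, with weight $\eta(1+\varepsilon)/\varepsilon$.

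The neighbors of a light arrival all lie in a given set of size $pm$ with probability

$$
\Psi(p)=\sum_{d\ge2}\frac{p^d}{d(d-1)}=p+(1-p)\ln(1-p).
$$

Note that $\Psi'=F^{-1}$, where $F(z)=1-e^{-z}$.

**The offline value.** Apply Proposition 4 to the light types alone. Route each type entirely to its neighbor with the largest $Z_j$. The vertex with the $k$-th smallest capacity then receives

$$
m\Big[\Psi\Big(\frac km\Big)-\Psi\Big(\frac{k-1}m\Big)\Big]=m\int_{(k-1)/m}^{k/m}F^{-1}(p)\,dp.
$$

Let $F_m$ be the empirical distribution function of the $Z_j$. The total flow in excess of the capacities is at most

$$
m\int_0^1\big|F^{-1}(p)-F_m^{-1}(p)\big|\,dp=m\int_0^\infty|F(z)-F_m(z)|\,dz.
$$

Since $\mathbb E|F(z)-F_m(z)|\le\sqrt{e^{-z}/m}$, the expected excess is at most $2\sqrt m$. So the maximum matching of the light arrivals has expected size at least $m-2\sqrt m$.

Now add one edge for each heavy type that arrives, displacing at most one light edge each time. This gives

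$$
\mathrm{OPT}\ge m-2\sqrt m-1+m\eta(1+\varepsilon)\frac{1-e^{-\varepsilon}}\varepsilon=(1+\eta-o(1))\,m.\tag{14}
$$

**The online value.** Fix an online algorithm, and let $v(t)>0$ be the expected fraction of unmatched offline vertices at time $t$. When the unmatched fraction is $q$, arrivals with an unmatched neighbor have total rate

$$
m\big(1-\Psi(1-q)\big)+m\varepsilon q\le m(1+\varepsilon)\,q(1-\ln q).
$$

Thus $v$ is Lipschitz. As $q(1-\ln q)$ is concave, Jensen's inequality gives $-v'\le(1+\varepsilon)\,v(1-\ln v)$ almost everywhere.

Put $s(t)=1-\ln v(t)$, so that $s(0)=1$ and $s'\le(1+\varepsilon)s$. Then

$$
(1+\varepsilon)\int_0^1(1-v)\,dt\ge\int_0^1\big(1-e^{1-s}\big)\frac{s'}s\,dt=D(s(1)),
\qquad\text{where }D(s)=\int_1^s\frac{1-e^{1-r}}r\,dr.
$$

In expectation, light edges earn at most $m(1-v(1))$, and heavy edges earn at most $m\eta(1+\varepsilon)\int_0^1v\,dt$. Therefore

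$$
\frac{\mathrm{ALG}}m\le\eta\varepsilon+H(s(1)),\qquad\text{where }H(s)=1-e^{1-s}+\eta\,(1-D(s)).
$$

The function $sH'(s)=se^{1-s}-\eta(1-e^{1-s})$ is decreasing on $[1,\infty)$, and it vanishes at $s_*$ by the choice of $\eta$. So $H$ is maximized at $s_*$. Together with (14),

$$
\limsup_{m\to\infty}\frac{\mathrm{ALG}}{\mathrm{OPT}}\le\frac{(1-e^{1-s_*})+\eta\,(1-D(s_*))}{1+\eta}.
$$

The right side is a weighted average of two numbers below $0.7027$. The first is $1-e^{-1.213}\approx0.702696$. By the Appendix, the second is

$$
1-D(s_*)=1-\ln s_*+e\int_1^{s_*}\frac{e^{-r}}r\,dr<1-0.794349+0.497041=0.702692.
$$

This proves the theorem in the Poisson model.

**The i.i.d. model.** The instance has total rate $n=m+1$. An algorithm for $n$ i.i.d. arrivals can be run on the first $\min\{N,n\}$ of the $N$ Poisson arrivals. The number $N$ is independent of the sequence of types, and the largest edge weight of a single arrival has expectation $O(1)$. Hence both $\mathrm{ALG}$ and $\mathrm{OPT}$ differ between the two models by $O(\mathbb E|N-n|)=O(\sqrt m)$, and the same bound holds. ∎

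The exact optimal ratio, which lies in $[0.7002,\,0.7027)$, remains open.

## Appendix: two integrals

For $0<p<q$,

$$
\int_p^q\frac{e^{-s}}s\,ds=\ln\frac qp+\sum_{k\ge1}(-1)^kd_k,\qquad d_k=\frac{q^k-p^k}{k\cdot k!}.
$$

We have $d_{k+1}\le q\,d_k/(k+1)$. For $q<3$, the terms therefore decrease from $k=2$ on, and the truncation error is at most the first omitted term. The entries below are rounded to six decimals.

| | $(p,q)=(s_0,s_1)$ | $(p,q)=(1,\,2.213)$ |
|---|---|---|
| $\ln(q/p)$ | 0.700000 | 0.794349 |
| $d_1$ | 1.109962 | 1.213000 |
| $d_2$ | 0.915655 | 0.974342 |
| $d_3$ | 0.522568 | 0.546549 |
| $d_4$ | 0.231213 | 0.239419 |
| $d_5$ | 0.084225 | 0.086795 |
| $d_6$ | 0.026197 | 0.026958 |
| $d_7$ | 0.007127 | 0.007340 |
| $d_8$ | 0.001725 | 0.001780 |
| $d_9$ | 0.000376 | 0.000389 |
| $d_{10}$ | 0.000075 | 0.000078 |
| $d_{11}$ | 0.000014 | 0.000014 |
| $d_{12}$ | 0.000002 | 0.000002 |
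| signed sum | 0.150595 | 0.182841 |

In both columns $d_{13}<10^{-6}$, so rounding and truncation together contribute an error below $10^{-5}$. Multiplying by $e$ gives

$$
0.4093<A<0.4094
\qquad\text{and}\qquad
e\int_1^{2.213}\frac{e^{-s}}s\,ds<0.497041.
$$
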